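\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{problem}{Problem}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\err}{err}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title{Expander codes and action versus representation containment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix a countably infinite group $G$. Unless otherwise specified, an action of $G$ is a measure preserving action on a standard probability space. An action $\mathbf{a}$ on $(X,\mu)$ is \textbf{weakly contained} in an action $\mathbf{b}$ on $(Y,\nu)$, written $\mathbf{a}\preceq\mathbf{b}$, if for every finite partition $(A_i)$ of $X$, finite $F\subseteq G$ and $\epsilon>0$, there is a partition $(B_i)$ of $Y$ with $|\mu(gA_i\cap A_j)-\nu(gB_i\cap B_j)|<\epsilon$ for all $g\in F$ and all $i,j$. An action that weakly contains every action is \textbf{action-maximal}. An action is \textbf{strongly ergodic} if every asymptotically invariant sequence of sets $A_n$ satisfies $\mu(A_n)(1-\mu(A_n))\to0$. Such an action does not weakly contain the trivial action $\boldsymbol\iota$ on $[0,1]$, so it is never action-maximal.

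The symbol $\preceq$ also stands for weak containment of unitary representations, and a representation that weakly contains all others is \textbf{representation-maximal}. We write $\lambda$ for the regular representation and $\infty\lambda$ for the sum of countably many copies of it. The \textbf{Koopman representation} of $\mathbf{a}$ is $\kappa^{\mathbf{a}}$, and $\kappa_0^{\mathbf{a}}$ is its restriction to functions of mean zero. Weak containment of actions implies weak containment of these representations, and Burton and Kechris \cite{BK} considered the converse.

\begin{problem}\label{p1}
Among the free, ergodic actions of $G$, is $\kappa_0^{\mathbf{a}}\preceq\kappa_0^{\mathbf{b}}$ sufficient for $\mathbf{a}\preceq\mathbf{b}$?
\end{problem}

They showed that it is not when $G=\mathbf{F}_\infty$. Using invariant random subgroups, they found a free, ergodic action $\mathbf{a}$ of $\mathbf{F}_\infty$ which is not action-maximal although $\kappa_0^{\mathbf{a}}$ is representation-maximal \cite[Theorem 1.2]{BK}. For certain free products of finite cyclic groups, Austin, Bowen and Shriver \cite{ABS} built from parity check codes an action that has completely positive entropy, and hence Lebesgue spectrum \cite{Se}, but is not weakly contained in a Bernoulli shift. For a general group one first meets a more basic question, \cite[Problem 3.21]{BK1}.

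\begin{problem}\label{p2}
Does every non-amenable group have continuum many weak equivalence classes of free, ergodic actions? Does it have a $\preceq$-antichain of such actions of size continuum?
\end{problem}

Ab\'ert and Elek \cite{AE} found such antichains for finitely generated non-abelian free groups and for linear groups with property (T). Bowen and Tucker-Drob \cite{BT} found continuum many classes for every group containing $\mathbf{F}_2$, using weakly inequivalent representations. As noted in \cite{BK1}, it was not known whether every non-amenable group has even three classes. We settle both problems for all groups.

\begin{theorem}\label{t1}
Let $G$ be non-amenable. There are free, mixing actions $\mathbf{a}_I$ of $G$, for $I\subseteq\mathbb{N}^+$, such that $\kappa_0^{\mathbf{a}_I}\cong\infty\lambda$ for every $I$, and
\[
\mathbf{a}_I\preceq\mathbf{a}_{I'}\iff I\subseteq I'.
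\]
\end{theorem}

These actions are strongly ergodic and spectrally isomorphic to the Bernoulli shift, and continuum many of them are pairwise $\preceq$-incomparable. In particular, every non-amenable group has a strongly ergodic action that is not weakly equivalent to the Bernoulli shift, which answers another question in \cite[Section 3]{BK1}. Since all free actions of an amenable group are weakly equivalent \cite[page 91]{K}, we also obtain:

\begin{corollary}
Problem \ref{p1} has a positive answer for $G$ if and only if $G$ is amenable.
\end{corollary}

We next turn to the maximality theorem of \cite{BK}. It cannot hold for amenable groups, by the fact just quoted. Nor can it hold for groups with property (T), since then $\kappa_0^{\mathbf{a}}$ has no almost invariant vectors when $\mathbf{a}$ is ergodic. We extend it to two classes of groups, in the first case with a much stronger conclusion.

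\begin{theorem}\label{t2}
Suppose that $G$ acts on a countable set $J$ with no invariant mean, and that for some $M\subseteq J$ the function $g\mapsto|gM\triangle M|$ is finite-valued and unbounded. Then there are a representation-maximal $\pi$ and free, weakly mixing, strongly ergodic actions $\mathbf{a}_I$, for $I\subseteq\mathbb{N}^+$, such that $\kappa_0^{\mathbf{a}_I}\cong\pi$ for every $I$, and $\mathbf{a}_I\preceq\mathbf{a}_{I'}\iff I\subseteq I'$. None of them is action-maximal.
\end{theorem}

The hypothesis holds if $G$ acts on a countable tree and some copy of $\mathbf{F}_2$ in $G$ acts freely on it: let $J$ be the set of oriented edges and $M$ the set of those pointing toward a fixed vertex. It also passes to $G$ from any quotient and, by inducing the action, from any subgroup of finite index. Thus Theorem \ref{t2} covers $\mathbf{F}_n$ for $2\leq n\leq\infty$, and every group that virtually maps onto $\mathbf{F}_2$.

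A group has \textbf{property MD} if the actions that factor through its finite quotients are dense in its space of actions \cite{K1}. This fails for $\mathrm{SL}_3(\mathbb{Z})$ (see \cite{B,K1}) and for every group that is not residually finite.

\begin{theorem}\label{t3}
Suppose that $G$ does not have property (T), and that some subgroup of $G$ has property (T) but not MD. Then $G$ has a free, weakly mixing action $\mathbf{a}$ which is not action-maximal, with $\kappa_0^{\mathbf{a}}$ representation-maximal.
\end{theorem}

We have not been able to decide whether this conclusion holds for every non-amenable group without property (T).

The actions in Theorem \ref{t1} come from the graph codes of Tanner \cite{Ta} and Sipser--Spielman \cite{SS}, placed on Cayley graphs of $G$, and we use the standard decoding estimate for such codes (see also \cite{Z}). Codes were used as an obstruction to weak containment in \cite{ABS}. Our interpolation argument follows the overlap gap method of Gamarnik--Sudan \cite{GS} and Popa's use of malleability and spectral gap \cite{P}. The main additional ingredient is a way to tell the codes apart from one another, given by Lemma \ref{frames} and Claim \ref{shrink}.

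Our notation is as follows. We put $[d]=\{1,\dots,d\}$ and $\mathbb{N}^+=\{1,2,\dots\}$, and $\PP$ denotes the probability measure at hand. For a sub-$\sigma$-algebra $\mathcal{B}$ of a probability space, the \textbf{coupling over} $\mathcal{B}$ is the law of a pair $(x,y)$ of conditionally independent samples given $\mathcal{B}$. For a function $f$ with finite range, let
\[
\err(f\mid\mathcal{B})=\PP\bigl(f(x)\neq f(y)\bigr)=\sum_c\bigl\|1_{f=c}-\EE(1_{f=c}\mid\mathcal{B})\bigr\|_2^2 .
\]
This decreases as $\mathcal{B}$ increases, and changes by at most $2\delta$ if $f$ is altered on a set of measure $\delta$. The conditionally most likely value of $f$ is a $\mathcal{B}$-measurable function $h$ with $\PP(f\neq h)\leq\err(f\mid\mathcal{B})$. If $\mathcal{A}$ and $\mathcal{B}$ are independent over a common subalgebra $\mathcal{C}$, their conditional expectations commute, with product $\EE(\cdot\mid\mathcal{C})$, so
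\begin{equation}\label{subadd}
\err(f\mid\mathcal{C})\leq\err(f\mid\mathcal{A})+\err(f\mid\mathcal{B}).
\end{equation}

\textbf{From now on, $G$ is non-amenable.}

\section{Proof of Theorem \ref{t1}}

We prove a relative version, which will also be used for Theorem \ref{t2}.

\begin{definition}\label{deform}
An action $\mathbf{b}$ on $Z$ is \textbf{deformable} if there are a strongly ergodic action $\widehat{\mathbf{b}}$ on a space $\widehat Z$ and factor maps $\pi_t:\widehat Z\to Z$, $t\in[0,1]$, such that $\pi_0,\pi_1$ are independent and $t\mapsto\pi_t^{-1}(B)$ is continuous in measure for each Borel $B\subseteq Z$.
\end{definition}

\begin{theorem}\label{rel}
If $\mathbf{b}$ is deformable, there are free, mixing actions $\mathbf{c}_0,\mathbf{c}_1,\dots$ such that, for every $m$, we have $\kappa_0^{\mathbf{c}_m}\cong\infty\lambda$ and $\mathbf{c}_m\npreceq\mathbf{b}\times\prod_{j\neq m}\mathbf{c}_j$.
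\end{theorem}

Granting this, put
\begin{equation}\label{aI}
\mathbf{a}_I=\mathbf{b}\times\mathbf{c}_0\times\prod_{j\in I}\mathbf{c}_j .
\end{equation}
If $I\subseteq I'$, then $\mathbf{a}_I$ is a factor of $\mathbf{a}_{I'}$. If $m\in I\setminus I'$, then $\mathbf{c}_m$ is weakly contained in $\mathbf{a}_I$ but not in $\mathbf{a}_{I'}$. By Fell's absorption principle, $\kappa_0^{\mathbf{a}_I}\cong\kappa_0^{\mathbf{b}}\oplus\infty\lambda$. Theorem \ref{t1} is the case in which $\mathbf{b}$ is the action on one point.

The four lemmas needed for Theorem \ref{rel} are collected in Subsection \ref{s1}. We deduce the theorem from them in Subsection \ref{s2} and supply their proofs in Subsection \ref{s3}.

\subsection{Statements of lemmas}\label{s1}

A \textbf{list} is a sequence $S=(s_1,\dots,s_d)$ in $G\setminus\{1\}$, with repetitions allowed, together with a fixed-point-free involution $i\mapsto\bar\imath$ of $[d]$ such that $s_{\bar\imath}=s_i^{-1}$. Put
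\[
T=\frac1d\sum_i s_i,\qquad\rho=\|\lambda(T)\|,\qquad D=\rho d .
\]
Note that $D\geq1$. We let $T$ act on functions through the Koopman representation.

\begin{lemma}\label{lists}
There is an integer $r\geq1$, depending only on $G$, with the following property. For every strongly ergodic action and every $\delta>0$, there are lists with $d$ arbitrarily large such that $\rho^r\leq1/d$ and $\|Tu\|_2\leq\delta$ for all $u$ of mean zero with $|u|\leq1$.
\end{lemma}

Let $\Sigma$ be a finite alphabet, always with at least two letters. A probability measure $\nu$ on $\Sigma^d$ is \textbf{$k$-uniform} if its marginal on any set of at most $k$ coordinates is uniform. The second lemma gives such measures for which small families of words overlap very little.

\begin{lemma}\label{codes}
For all integers $1\leq k<d$ and $N\geq2$ there are an alphabet $\Sigma$ and a $k$-uniform measure $\nu$ on $\Sigma^d$, with rational values, whose support $C$ has the following property. Every subset of $C$ of size at most $N$ can be ordered so that each of its words $c$ has at most $4k+2$ coordinates $i$ for which $c(i)=c'(i)$ for some earlier word $c'$.
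\end{lemma}

A list $S$ defines a $d$-regular multigraph on $G$ without loops. Its edge set $E$ consists of the pairs $e(g,i)=\{(g,i),(gs_i,\bar\imath)\}$, and $e(g,i)$ joins $g$ to $gs_i$. The group acts freely on $E$ by left translation. Since the adjacency operator has norm $D$,
\begin{equation}\label{sparse}
\text{every finite subgraph has average degree at most }D.
\end{equation}
Let $E(v)$ be the set of edges at $v$, called the \textbf{star} of $v$. For $A\subseteq E$, let $W(A)=\{v:E(v)\subseteq A\}$. We say that $A$ is \textbf{$t$-closed} if it is finite and $|A\cap E(v)|\leq t$ for all $v\notin W(A)$. An intersection of $t$-closed sets is $t$-closed, and the union of a $t$-closed set and a $t'$-closed set is $(t+t')$-closed.

For $x\in\Sigma^E$, the \textbf{word at} $v$ is $x[v]=(x(e(v,i)))_{i\in[d]}$. Given $\nu$, put $p_v(x)=|\Sigma|^d\nu(x[v])$ and $p_W=\prod_{v\in W}p_v$. Densities on finite sets will always be relative to the uniform probability measure.

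\begin{lemma}\label{measure}
Let $S$ be a list, let $k$ be a real number with $3D\leq k<d$, and let $\nu$ be $k$-uniform on $\Sigma^d$.
\begin{enumerate}[(i)]
\item If $D\leq t<d$, every finite $A\subseteq E$ can be enlarged, by adding stars, to a $t$-closed set of size at most $5d|A|/t$.
\item There is a unique probability measure $\mu$ on $\Sigma^E$ whose marginal on each $(k-D)$-closed set $A$ has density $p_{W(A)}$. This remains true if each vertex is given its own $k$-uniform measure.
\item If $A$ is $t$-closed, $B$ is $t'$-closed and $t+t'+D\leq k$, then $x|_A$ and $x|_B$ are independent given $x|_{A\cap B}$.
\item The shift action $\mathbf{c}$ on $(\Sigma^E,\mu)$ is measure preserving, free and mixing, and $\kappa_0^{\mathbf{c}}\cong\infty\lambda$.
\end{enumerate}
\end{lemma}

The last lemma realizes several couplings at once, using a bounded number of samples.

\begin{definition}
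An \textbf{$n$-index set} is a non-empty finite set $Q$ with fixed-point-free permutations $\sigma_1,\dots,\sigma_n$. A \textbf{$Q$-frame} for sub-$\sigma$-algebras $\mathcal{B}_1,\dots,\mathcal{B}_n$ of a probability space is a family $(x^a)_{a\in Q}$ of random points of that space such that, for all $a$ and $i$, the law of $(x^a,x^{\sigma_ia})$ is the coupling over $\mathcal{B}_i$.
\end{definition}

We view $\{0,1\}^n$ as an index set in which $\sigma_i$ flips the $i$th coordinate. A set of edges is identified with the $\sigma$-algebra that it generates.

\begin{lemma}\label{frames}
In the setting of Lemma \ref{measure}, let $n\geq1$ and $t\geq D$.
\begin{enumerate}[(i)]
\item If $nt+2D\leq k$, then any $t$-closed sets $A_1,\dots,A_n$ have a $\{0,1\}^n$-frame.
\item Suppose that $t+4D\leq k$ and $\nu$ has rational values. For each $\delta>0$ there is an $n$-index set $Q$ with the following property. For any $t$-closed sets $A_1,\dots,A_n$, there is a $2D$-closed set $K$ with $|K|\leq\delta|\bigcup_iA_i|$ such that $A_1\cup K,\dots,A_n\cup K$ have a $Q$-frame.
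\end{enumerate}
\end{lemma}

It is essential that $Q$ does not depend on the sets $A_i$.

\subsection{Main argument}\label{s2}

Let $\mathbf{b},\widehat{\mathbf{b}},\pi_t$ be as in Definition \ref{deform}, let $r$ be as in Lemma \ref{lists}, and set
\[
\eta=\frac{4^{-3r}}{100},\qquad\gamma=\eta^2 .
\]
Using Lemma \ref{lists}, choose lists $S_m$, $m\geq0$, with data $d_m,T_m,\rho_m,D_m,E_m$, so that the $d_m$ increase and
\begin{equation}\label{param}
\rho_m^r\leq\frac1{d_m},\qquad\rho_m\leq\frac{\gamma}{8d_{m-1}},\qquad d_m>\frac{10}{\gamma}\Bigl(\frac{120}{\gamma}\Bigr)^{3r},
\end{equation}
where $d_{-1}=1$. We also require that $\|T_mu\|_2^2\leq\gamma/2$ for all $u$ on $\widehat Z$ of mean zero with $|u|\leq1$. Put $k_m=\gamma d_m$, so that $8D_m\leq k_m$.

We choose $k_m$-uniform measures $\nu_m$ on $\Sigma_m^{d_m}$ recursively. For each $j<m$, let $Q_{j,m}$ be the index set given by Lemma \ref{frames}(ii) for $S_j,\nu_j$, with $n=d_m$, $t=k_j/4$ and $\delta=\rho_m/d_m$. Let
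\[
Q_m=\{0,1\}^{d_m}\times\prod_{j<m}Q_{j,m},
\]
with each $\sigma_i$ acting diagonally. Now take $\nu_m$ from Lemma \ref{codes}, with $d=d_m$, $k=\lfloor k_m\rfloor$ and $N=|Q_m|$. Let $\mathbf{c}_m$ be the action given by Lemma \ref{measure}.

Fix $m$, and drop this subscript from $S,d,T,\rho,Q,\nu$. Let $C$ be the support of $\nu$. The bound in Lemma \ref{codes} is $4\lfloor\gamma d\rfloor+2\leq5\gamma d$. In particular,
\begin{equation}\label{dist}
\text{distinct words of $C$ differ in more than $d/2$ coordinates.}
\end{equation}
Let $X$ be the space of $\prod_{j\neq m}\mathbf{c}_j$ and let $Y=Z\times X$. For every Borel set $R\subseteq\widehat Z\times X$, and hence also for every Borel set $R\subseteq Y$, we have
\begin{equation}\label{gap}
\|T1_R\|_2^2\leq\PP(R)^2+\gamma .
\end{equation}
Indeed, write $1_R=\PP(R)+u+u'$, where $u=\EE(1_R\mid\widehat Z)-\PP(R)$. The three terms lie in orthogonal invariant subspaces, the last of which is a multiple of $\lambda$. Thus $\|Tu\|_2^2\leq\gamma/2$ and $\|Tu'\|_2^2\leq\rho^2\leq\gamma/2$.

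The \textbf{defect} of a map $f:Y\to C$ is the measure of the set of $y$ for which
\begin{equation}\label{cons}
f(y)(i)=f(s_i^{-1}y)(\bar\imath)
\end{equation}
fails for some $i\in[d]$. On the space of $\mathbf{c}_m$, the map $x\mapsto x[1]$ takes values in $C$ and has defect zero. It takes each value with probability at most $1/2$, since each letter is uniformly distributed. Suppose that $\mathbf{c}_m\preceq\mathbf{b}\times\prod_{j\neq m}\mathbf{c}_j$. Then there is $f:Y\to C$ of defect at most $\gamma$ with
\begin{equation}\label{nonconst}
\err(f\mid\{\emptyset,Y\})=1-\sum_c\PP(f=c)^2>\frac13 .
\end{equation}
We will show that $\err(f\mid X)\leq\eta$ and $\err(f\mid Z)\leq\eta$. By (\ref{subadd}), this contradicts (\ref{nonconst}).

\begin{claim}\label{ogp}
$\err(f\mid X)<\eta$.
\end{claim}

\begin{proof}
Let $R_t=\{(z,x)\in\widehat Z\times X:f(\pi_0z,x)\neq f(\pi_tz,x)\}$. If $(z,x)\in R_t$ and (\ref{cons}) holds at both points for all $i$, then $T1_{R_t}(z,x)\geq1/2$ by (\ref{dist}). So (\ref{gap}) gives
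\[
\PP(R_t)\leq2\gamma+4\|T1_{R_t}\|_2^2\leq6\eta^2+4\PP(R_t)^2 .
\]
Hence $\PP(R_t)\neq\eta$ for all $t$. As $\PP(R_t)$ is continuous and vanishes at $0$, we get $\err(f\mid X)=\PP(R_1)<\eta$.
\end{proof}

To treat $\err(f\mid Z)$, put $t_j=k_j/4$ for $j<m$ and $t_j=k_j/(2d)$ for $j>m$. By (\ref{param}), $t_j\geq D_j$ in both cases. A \textbf{window} is a finite set $A=\bigsqcup_{j\neq m}A_j$ with $A_j\subseteq E_j$, and it is \textbf{closed} if each $A_j$ is $t_j$-closed. Let $\mathcal{F}_A$ be the $\sigma$-algebra generated by $Z$ and the coordinates in $A$, and write $\varepsilon(A)=\err(f\mid\mathcal{F}_A)$. We describe two operations on closed windows. The first lowers the error and enlarges the window, and the second does the reverse.

\begin{claim}\label{decode}
For every closed window $A$ there is a closed window $A'$ with
\[
|A'|\leq\frac{10d^2}{\gamma}|A|,\qquad\varepsilon(A')\leq32\varepsilon(A)^2+34\gamma .
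\]
\end{claim}

\begin{proof}
By Lemma \ref{measure}(i), $\bigcup_is_iA$ lies in a closed window $A'$ of the stated size. Choose an $\mathcal{F}_A$-measurable $h:Y\to C$ such that $R=\{f\neq h\}$ has measure at most $\varepsilon(A)$. The word $w(y)=(h(s_i^{-1}y)(\bar\imath))_{i\in[d]}$ is $\mathcal{F}_{A'}$-measurable. If (\ref{cons}) holds at $y$ for all $i$ and $T1_R(y)<1/4$, then $w(y)$ differs from $f(y)$ in fewer than $d/4$ coordinates. By (\ref{dist}), $f(y)$ is then the word of $C$ nearest to $w(y)$. By (\ref{gap}), the remaining $y$ have measure at most $\gamma+16(\varepsilon(A)^2+\gamma)$, and $\varepsilon(A')$ is at most twice this.
\end{proof}

\begin{claim}\label{shrink}
For every closed window $A$ there is a closed window $A'$ with
\[
|A'|\leq\frac{120\rho}{\gamma}|A|,\qquad\varepsilon(A')+12\gamma\leq4\bigl(\varepsilon(A)+12\gamma\bigr).
\]
\end{claim}

\begin{proof}
Apply Lemma \ref{frames} to $s_1A_j,\dots,s_dA_j$, using (ii) if $j<m$ and (i) if $j>m$. The latter is possible because $dt_j+2D_j\leq k_j$. Pull the resulting frames back to $Q$, take them independently for different $j$, and give all the points the same random $Z$-coordinate. This yields a $Q$-frame $(y^a)$ for the $\sigma$-algebras $\mathcal{F}_{B_i}$, where $B_i=s_iA\cup K$. Here $|K|\leq\rho|A|$, each $K_j$ is $2D_j$-closed, and $K_j=\emptyset$ for $j>m$.

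Put $c_a=f(y^a)$. There are at most $|Q|$ distinct words $c_a$, and we order them as in Lemma \ref{codes}. Call $(a,i)$ \emph{repeated} if $c_a$ agrees at $i$ with an earlier word. At most $5\gamma d|Q|$ pairs are repeated. If $c_a\neq c_{\sigma_ia}$ but $c_a(i)=c_{\sigma_ia}(i)$, then one of $(a,i)$ and $(\sigma_ia,i)$ is repeated. So this happens for at most $10\gamma d|Q|$ pairs $(a,i)$. Taking expectations gives
\[
\frac1d\sum_i\varepsilon(B_i)\leq10\gamma+\frac1d\sum_i\err\bigl(f(\cdot)(i)\mid\mathcal{F}_{B_i}\bigr).
\]
Outside a set of measure at most $\gamma$, $f(y)(i)$ equals the coordinate $\bar\imath$ of $f(s_i^{-1}y)$. The error of $y\mapsto f(s_i^{-1}y)$ given $\mathcal{F}_{s_iA}$ is $\varepsilon(A)$. Therefore
\[
\frac1d\sum_i\varepsilon(B_i)\leq\varepsilon(A)+12\gamma .
\]
Since $G$ acts freely on $\bigsqcup_jE_j$, we also have
\[
\frac1d\sum_i|A\cap B_i|\leq\langle T1_A,1_A\rangle+|K|\leq2\rho|A| .
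\]
By Markov's inequality, some $i$ satisfies both $\varepsilon(B_i)\leq3(\varepsilon(A)+12\gamma)$ and $|A\cap B_i|\leq6\rho|A|$.

As $2t_j+3D_j\leq k_j$ for all $j\neq m$, Lemma \ref{measure}(iii) shows that $\mathcal{F}_A$ and $\mathcal{F}_{B_i}$ are independent over $\mathcal{F}_{A\cap B_i}$. By (\ref{subadd}), $\varepsilon(A\cap B_i)\leq4\varepsilon(A)+36\gamma$. The components of $A\cap B_i$ with $j>m$ are already $t_j$-closed. By Lemma \ref{measure}(i), those with $j<m$ can be made $t_j$-closed at the cost of a factor $20/\gamma$ in size. This gives $A'$.
\end{proof}

Every window lies in a closed one, so by martingale convergence there is a closed window $A$ with $\varepsilon(A)\leq\eta$. Choose one of least size. Apply Claim \ref{decode} once and then Claim \ref{shrink} $3r$ times. The resulting closed window $A'$ satisfies
\[
\varepsilon(A')\leq4^{3r}(32\eta^2+46\gamma)=78\cdot4^{3r}\eta^2\leq\eta,
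\qquad
|A'|\leq\frac{10d^2}{\gamma}\Bigl(\frac{120\rho}{\gamma}\Bigr)^{3r}|A| .
\]
By (\ref{param}), the coefficient of $|A|$ is less than $1$. Minimality forces $A=\emptyset$, that is, $\err(f\mid Z)\leq\eta$. Together with Claim \ref{ogp}, this proves Theorem \ref{rel}.

\subsection{Proofs of lemmas}\label{s3}

\begin{proof}[Proof of Lemma \ref{lists}]
By Kesten's criterion, there is a finite symmetric set $F$ whose uniform measure $P$ satisfies $\theta=\|\lambda(P)\|<1$. Choose $r$ with $\theta^r|F|<1$.

Let $R$ be a symmetric probability measure on $G$ with full support and $R(1)\geq1/2$. It acts as a positive contraction, so $\|(1-R)R^n\|\to0$. If the functions $u_n$ have mean zero and $|u_n|\leq1$, it follows that $R^nu_n$ is a uniformly bounded, asymptotically invariant sequence of mean zero. Strong ergodicity, applied to level sets, gives $\|R^nu_n\|_2\to0$. Approximating a large power of $R$ in $\ell^1(G)$, we find a finitely supported, symmetric, rational probability measure $R'$ such that $\|R'u\|_2\leq\delta/4$ for all $u$ as in the statement.

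The symmetric measure $P^nR'P^n$ satisfies the same bound. Its norm in $\lambda$, and hence its mass $\alpha$ at $1$, is at most $\theta^{2n}$. The measure $T=(P^nR'P^n-\alpha1_G)/(1-\alpha)$ comes from a list of length $d=O(|F|^{2n})$, where we double all multiplicities to obtain the involution. For large $n$ we have $\rho\leq4\theta^{2n}$ and $\|Tu\|_2\leq2(\delta/4+\alpha)\leq\delta$. Finally, $\rho^rd\to0$ and $d\geq1/\rho\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{codes}]
Let $\Sigma$ be an elementary abelian $2$-group of order $q$, and let $c_1,\dots,c_M$ be independent uniform words in $\Sigma^d$, where $M=q^{2k+1}$. We show that $C=\{c_1,\dots,c_M\}$ works with probability tending to $1$ as $q\to\infty$.

Call a set of $n$ indices, $2\leq n\leq N$, \emph{bad} if each of the corresponding words has at least $4k+3$ coordinates at which it agrees with another of them. Let $P_i$ be the partition of these indices according to the $i$th letter. For a bad set, $\sum_i(n-|P_i|)\geq n(4k+3)/2$. A given sequence of partitions occurs with probability at most $q^{-\sum_i(n-|P_i|)}$, and the number of such sequences does not depend on $q$. So the expected number of bad sets of size $n$ is
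\[
O\bigl(M^nq^{-n(4k+3)/2}\bigr)=O(q^{-n/2}).
\]
If there are no bad sets, the required ordering is obtained by choosing its last word first and continuing backward.

It remains to find $\nu$. Let $\psi:\Sigma^d\to\{\pm1\}^h$ list the non-trivial characters that involve at most $k$ coordinates. Then $h\leq2^dq^k$, so $h^2/M\to0$. Put
\[
u=\frac1M\sum_j\psi(c_j),\qquad V=\frac1M\sum_j\psi(c_j)\psi(c_j)^{\top}.
\]
By orthogonality of characters, $\EE|u|^2=h/M$ and $\EE\|V-\mathrm{Id}\|_{HS}^2\leq h^2/M$. So with probability tending to $1$ we have $\|V^{-1}\|\leq2$ and $\sqrt h\,|u|\leq1/4$. The rational numbers $w_j=1-\langle V^{-1}u,\psi(c_j)\rangle$ are then positive, and $\sum_jw_j\psi(c_j)=0$. Thus the normalization of $\sum_jw_j\delta_{c_j}$ is $k$-uniform.
\end{proof}

\begin{proof}[Proof of Lemma \ref{measure}]
(i) As long as some vertex has more than $t$ but fewer than $d$ edges in the current set, add its star. Let $W$ be the set of vertices used up to some stage. Each had more than $t$ edges that lie in $A$ or lead to previously used vertices. By (\ref{sparse}), $t|W|\leq2|A|+D|W|/2$, so $|W|\leq4|A|/t$. The process therefore stops, at a set of size at most $|A|+4d|A|/t$.

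(ii) Let $A\subseteq A'$ be $(k-D)$-closed, and suppose that $W(A)\subsetneq W\subseteq W(A')$. By (\ref{sparse}), some $v\in W\setminus W(A)$ has at most $D$ edges to $W\setminus W(A)$. It also has at most $k-D$ edges in $A$. Its remaining edges lie outside $A$ and occur in no factor of $p_W$ other than $p_v$. By $k$-uniformity, averaging over their letters turns $p_W$ into $p_{W\setminus\{v\}}$. By induction, the marginal of $p_{W(A')}$ on $A$ is $p_{W(A)}$. The case $A=\emptyset$ shows that these are probability densities. Now apply (i) and Kolmogorov's extension theorem. We never used that the vertices carry the same measure.

(iii) Since $t+t'<d$, we have $W(A\cup B)=W(A)\cup W(B)$. By (ii), the density on $A\cup B$ is a function of $x|_A$ times a function of $x|_B$.

(iv) Invariance follows from uniqueness. Finite subsets of $\{e(g,1):g\in G\}$ are $2$-closed and contain no star, so the letters on these edges are independent and uniform. Thus the Bernoulli shift on $\Sigma^G$ is a factor of $\mathbf{c}$. In particular $\mathbf{c}$ is free and $\kappa_0^{\mathbf{c}}$ contains $\infty\lambda$.

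Let $u$ have mean zero and depend only on a $D$-closed set $A$. For all but finitely many $g$ we have $gA\cap A=\emptyset$, and then $\langle gu,u\rangle=0$ by (iii). A finitely supported positive definite function is a coefficient of $\lambda$, so the cyclic representation generated by $u$ embeds in $\lambda$. Such $u$ are dense, so $\kappa_0^{\mathbf{c}}$ embeds in $\infty\lambda$. Hence $\kappa_0^{\mathbf{c}}\cong\infty\lambda$, and $\mathbf{c}$ is mixing.
\end{proof}

\begin{proof}[Proof of Lemma \ref{frames}]
We begin with a construction common to both parts. Let $A=\bigcup_iA_i$, and apply Lemma \ref{measure}(i) to the union of the stars that meet $A$. We get a $2D$-closed set $U\supseteq A$ which is the union of the stars of $W=W(U)$, with $|W|\leq c|A|$ for a constant $c$ depending only on $S$.

Put $W_0=W$, and let $W_{l+1}$ consist of the vertices of $W_l$ with more than $2D$ edges to $W_l$. By (\ref{sparse}), $|W_{l+1}|\leq|W_l|/2$. For (i), choose $L$ with $W_L=\emptyset$. For (ii), choose $L$, independently of $A$, with $2^{-L}cd\leq\delta$. Let $K$ be the union of the stars of $W_L$. A vertex outside $W$ has at most $2D$ edges in $U$, and a vertex of $W_l\setminus W_{l+1}$ has at most $2D$ edges to $W_l$. So $K$ is $2D$-closed and $W(K)=W_L$. In (i) it is empty, and in (ii) it has the required size.

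Put $B_i=A_i\cup K$, which is $(k-D)$-closed. It suffices to construct the restrictions $x^a|_U$ of a frame for these sets. We can then extend each to $E$ according to the conditional law of $\mu$, independently for different $a$.

Split each of $W_{L-1}\setminus W_L,\dots,W_0\setminus W_1$ into $d+1$ independent sets, possibly empty. We treat these $L(d+1)$ sets in this order and call them \emph{rounds}. An edge at $v\in W\setminus W_L$ is \emph{old} if it leads to $W_L$ or to an earlier round, and \emph{new} otherwise. There are at most $2D$ old edges at $v$. Write $\nu_{v,x}$ for $\nu$ conditioned to agree with $x$ on the old edges at $v$.

By Lemma \ref{measure}(ii), the coupling over $B_i$, restricted to $U$, has density
\begin{equation}\label{dens}
\prod_{v\in W(B_i)}p_v(x)\prod_{v\in W\setminus W(B_i)}p_v(x)p_v(y)
\end{equation}
on the set of pairs with $x|_{B_i}=y|_{B_i}$. It can be sampled by first drawing $x|_K=y|_K$ according to $\mu$, and then using the following rule, independently at the vertices $v$ of each successive round.
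\begin{itemize}
\item[$(*)_i$] Draw $x[v]$ and $y[v]$ with laws $\nu_{v,x}$ and $\nu_{v,y}$, equal on $B_i\cap E(v)$ and independent given these common letters.
\end{itemize}
To check this, suppose first that $v\in W(B_i)$. Then the two laws coincide, and the new letters have density $p_v(x)$. If $v\notin W(B_i)$, at most $k$ edges at $v$ are old or in $B_i$. Both laws are then uniform on the new edges in $B_i$, and the new letters have density $p_v(x)p_v(y)$. Multiplying these densities and $p_{W_L}(x)$ gives (\ref{dens}).

We give all the $x^a$ the same random restriction to $K$. It remains to make each pair $(x^a,x^{\sigma_ia})$ obey $(*)_i$ in every round.

\medskip
{\it Part} (i). Call a new edge at $v$ \emph{marked} if it lies in some $B_i$ with $v\notin W(B_i)$. At most $2D+nt\leq k$ edges at $v$ are old or marked. So we may sample $\nu_{v,x}$ by putting independent uniform letters $\xi_e$ on the marked edges, and then completing the word by a fixed rule that uses one more uniform variable $\zeta_v\in[0,1]$.

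For $a\in\{0,1\}^n$, construct $x^a$ in this way, using a copy of $\xi_e$ indexed by the restriction of $a$ to $\{i:e\notin B_i\}$, and a copy of $\zeta_v$ indexed by the restriction of $a$ to $\{i:v\notin W(B_i)\}$. All the copies are independent. If $v\in W(B_i)$, then $x^a$ and $x^{\sigma_ia}$ use the same variables at $v$. Otherwise they share exactly the variables $\xi_e$ of the new edges in $B_i$. In both cases $(*)_i$ holds.

\medskip
{\it Part} (ii). Let $h$ be a common denominator of the values of $\nu$. By $k$-uniformity, it is also one for every $\nu_{v,x}$. We start with the index set $\{0,1\}^n$ and enlarge it in each round. Suppose that the earlier rounds have been carried out with an index set $Q$.

For $v$ in the present round and $a\in Q$, choose $\ell_{v,a}:[h]\to\Sigma^d$ that sends the uniform measure to $\nu_{v,x^a}$. For each $i$, choose $\tau^v_{a,i}$ uniformly at random among the permutations $\tau$ of $[h]$ such that $\ell_{v,a}(u)$ and $\ell_{v,\sigma_ia}(\tau u)$ agree on $B_i\cap E(v)$ for all $u$. Such permutations exist because the two laws have the same marginal on this set. For an independent uniform $u\in[h]$, the pair $(\ell_{v,a}(u),\ell_{v,\sigma_ia}(\tau^v_{a,i}u))$ has the law in $(*)_i$.

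The array $\tau^v$ belongs to the finite set $\Pi=\mathrm{Sym}(h)^{Q\times[n]}$. Define a new index set by
\[
Q'=Q\times\mathrm{Sym}(h)^{\Pi},\qquad
\sigma_i\bigl(a,(\alpha_\tau)_{\tau\in\Pi}\bigr)=\bigl(\sigma_ia,(\tau_{a,i}\alpha_\tau)_{\tau\in\Pi}\bigr).
\]
Let $x^{(a,\alpha)}$ agree with $x^a$ on the edges already treated. Take a further uniform $u_v\in[h]$, making all the random choices independently, and put
\[
x^{(a,\alpha)}[v]=\ell_{v,a}(\alpha_{\tau^v}u_v).
\]
For fixed $(a,\alpha)$, the element $\alpha_{\tau^v}u_v$ is uniform and independent of $\tau^v$. Thus each pair $(x^{a'},x^{\sigma_ia'})$, $a'\in Q'$, obeys $(*)_i$, independently at the different vertices of the round. The set $Q'$ depends only on $Q$, $n$ and $h$. After $L(d+1)$ rounds we therefore reach an index set that does not depend on the $A_i$.
\end{proof}

\section{Proof of Theorem \ref{t2}}

It is enough to find a weakly mixing, deformable action $\mathbf{b}$ with $\kappa_0^{\mathbf{b}}$ representation-maximal. Indeed, the actions (\ref{aI}) are then free and weakly mixing, and we can take $\pi=\kappa_0^{\mathbf{b}}\oplus\infty\lambda$. They are strongly ergodic because $\mathbf{b}$, as a factor of $\widehat{\mathbf{b}}$, is strongly ergodic, and $\infty\lambda$ has no almost invariant vectors. We will take $\mathbf{b}$ to be a Poisson suspension.

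For $\omega\in\{0,1,*\}^J$, let $N(\omega)=\{j:\omega(j)=1-1_M(j)\}$, and let $\Omega_0$ be the set of $\omega$ for which $N(\omega)$ is finite. For $0<t<1$, give the letters $0,1,*$ the masses $t,t,1-t$, and let $m_t$ be the restricted product measure on $\Omega_0$. Explicitly, the set $\Delta_F=\{N=F\}$ has measure $t^{|F|}$, and on it the coordinates outside $F$ are independent and equal to $*$ with probability $1-t$. Changing $M$ by a finite set changes neither $\Omega_0$ nor $m_t$, so the shift action of $G$ preserves both.

A point of $\Delta_F\cap g\Delta_{F'}$ has the letter $*$ throughout $(gM\triangle M)\setminus(F\cup gF')$. Hence
\begin{equation}\label{coef}
m_t(\Delta_F\cap g\Delta_{F'})\leq(1-t)^{|gM\triangle M|-|F|-|F'|},
\end{equation}
with equality when $F=F'=\emptyset$.

Since $J$ has no invariant mean, there are a finite $S\subseteq G$ and $\delta>0$ such that every probability vector $\theta\in\ell^1(J)$ satisfies
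\begin{equation}\label{reiter}
\max_{g\in S}\|g\theta-\theta\|_1\geq\delta .
\end{equation}

\begin{claim}
There are a finite union $\Delta$ of sets $\Delta_F$ and a Borel map $\theta$ from $\Omega_0$ to the probability vectors on $J$ such that $\|g\theta(\omega)-\theta(g\omega)\|_1\leq\delta/4$ for all $g\in S$ and $\omega\notin\Delta$.
\end{claim}

\begin{proof}
Enumerate $G$ as $g_1,g_2,\dots$, and exhaust $J$ by finite sets $J_1\subseteq J_2\subseteq\cdots$ with $g_l^{\pm1}J_n\subseteq J_{n+1}$ for $l\leq n$. The function $w(j)=\min\{n:j\in J_n\}$ is finite-to-one, and $|w(g_lj)-w(j)|\leq l$. Write $w(F)=\sum_{j\in F}w(j)$. Put $\theta(\omega)=w1_{N(\omega)}/w(N(\omega))$, with an arbitrary fixed value when $N(\omega)=\emptyset$. For $g=g_l$ we have $N(g\omega)\triangle gN(\omega)\subseteq gM\triangle M$, so
\[
\|g(w1_{N(\omega)})-w1_{N(g\omega)}\|_1\leq l|N(\omega)|+w(gM\triangle M).
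\]
As $w$ is finite-to-one, $|F|/w(F)\to0$ when $w(F)\to\infty$. So we can take $\Delta=\{\omega:w(N(\omega))\leq R\}$ for large $R$.
\end{proof}

Let $\mathbf{y}$ be an action on $(Y,\nu)$ with $\kappa^{\mathbf{y}}$ representation-maximal, for example a suitable Gaussian action \cite[Appendix E]{K}. Let $\Omega$ be the disjoint union, over $n\geq2$, of the spaces $(\Omega_0\times Y,\epsilon_nm_{1/n}\times\nu)$, and put $\widehat\Omega=\Omega\times[0,2]$, with $G$ acting trivially on the interval. Lift $\theta$ and $\Delta$ to $\widehat\Omega$, and choose the $\epsilon_n>0$ so small that $\Delta$ has measure at most $\delta/32$ there.

Let $\mathbf{b}$ and $\widehat{\mathbf{b}}$ be the actions on the Poisson processes on $\Omega$ and $\widehat\Omega$. Let $\pi_t$ keep the points in $\Omega\times[t,t+1]$ and project them to $\Omega$. These are factor maps, and $\pi_0,\pi_1$ are independent. The continuity in Definition \ref{deform} is clear for events that depend on a set of finite measure, and follows for all events by approximation.

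We use the Fock space decomposition \cite[Chapter 18]{LP}. It identifies the $L^2$ space of the Poisson process on $\widehat\Omega$, isometrically and equivariantly, with $\bigoplus_{n\geq0}L^2_{\mathrm{sym}}(\widehat\Omega^n)$, and similarly for $\Omega$. Conditional expectation given the points outside $\Delta$ multiplies the $n$th component by the indicator of $(\widehat\Omega\setminus\Delta)^n$.

In particular, $\kappa_0^{\mathbf{b}}$ contains $\bigl(\bigoplus_nL^2(m_{1/n})\bigr)\otimes\kappa^{\mathbf{y}}$. By (\ref{coef}), the unit vectors $1_{\Delta_\emptyset}\in L^2(m_{1/n})$ are almost invariant as $n\to\infty$. So $\kappa^{\mathbf{y}}\preceq\kappa_0^{\mathbf{b}}$, and $\kappa_0^{\mathbf{b}}$ is representation-maximal. Again by (\ref{coef}), along a sequence with $|gM\triangle M|\to\infty$ the Koopman operators on $L^2(\widehat\Omega)$ tend weakly to zero, and so do their tensor powers. Thus $\widehat{\mathbf{b}}$ and $\mathbf{b}$ are weakly mixing.

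It remains to show that $\widehat{\mathbf{b}}$ is strongly ergodic. If not, then, being ergodic, it has an asymptotically invariant sequence of sets of measure $1/2$ \cite{JS}. For a set $B$ of measure $1/2$, let $(u_n)_{n\geq1}$ be the Fock components of $u=2\cdot1_B-1$, and define a probability density on $\widehat\Omega$ by
\[
\phi_B(\omega)=\sum_{n\geq1}\int|u_n(\omega,\omega_2,\dots,\omega_n)|^2\,d\omega_2\cdots d\omega_n .
\]
By Cauchy--Schwarz, $\|g\phi_B-\phi_B\|_1\leq2\|gu-u\|_2$. Also, $\int_\Delta\phi_B$ is at most the squared distance from $u$ to the functions of the points outside $\Delta$. The process has a point in $\Delta$ with probability at most $\delta/32$, so $\int_\Delta\phi_B\leq\delta/8$. The probability vector $\theta_B=\int\theta(\omega)\phi_B(\omega)\,d\omega$ therefore satisfies, for $g\in S$,
\begin{align*}
\|g\theta_B-\theta_B\|_1&\leq\|g\phi_B-\phi_B\|_1+\int\|g\theta(\omega)-\theta(g\omega)\|_1\,\phi_B(\omega)\,d\omega\\
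&\leq2\|gu-u\|_2+\delta/2 .
\end{align*}
For $B$ far enough along the sequence, this contradicts (\ref{reiter}).

\section{Proof of Theorem \ref{t3}}

As $G$ does not have property (T), it has a weakly mixing representation $\sigma$ with almost invariant vectors \cite{BV}. Let $\pi_\infty$ be representation-maximal. Then $\pi=(\sigma\otimes\pi_\infty)\oplus\lambda$ is weakly mixing and representation-maximal. The Gaussian action $\mathbf{a}$ of its underlying orthogonal representation is free and weakly mixing, and $\kappa_0^{\mathbf{a}}$ contains $\pi$. Suppose that $\mathbf{a}$ is action-maximal, and let $H\leq G$ be an infinite subgroup with property (T). We show that $H$ has MD. This proves the theorem, since finite groups have MD.

The restriction of $\mathbf{a}$ to $H$ is action-maximal \cite[page 74]{K}. Split $\pi|_H$ into a sum of finite-dimensional representations and a weakly mixing part. Let $\Lambda$ be the closure of the image of $H$ in the unitary group of the first part, and let $\mathbf{b}$, on $Z$, be the Gaussian action of the second. The compact group $\Lambda$ acts on the Gaussian space $V$ of the first part. The map $(\xi,v)\mapsto\xi v$ exhibits $V$ as a factor of $\Lambda\times V$, where $H$ acts by left translation on $\Lambda$ and trivially on the second coordinate. So the action of $H$ on $[0,1]\times\Lambda\times Z$, trivial on $[0,1]$, is action-maximal.

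Let $\widehat Z=Z\times Z$. Rotating two independent Gaussian processes into one another gives a continuous path of factor maps $\pi_t:\widehat Z\to Z$ joining the two coordinate projections. The action of $H$ on $\Lambda\times\widehat Z$ is ergodic, since $\mathbf{b}$ is weakly mixing.

By property (T), there is a list in $H$ such that $T$ has norm at most $1/9$ in every representation without invariant vectors. (Take a high power of a lazy random walk on a generating set and remove its mass at $1$.) Repeating the list, we may assume that $k=d/3$ is an integer. Note that $3D\leq k$.

Take any action of $H$ on a space $X$ and any finite partition of $X$. View the partition as a map $\phi:X\to\mathbb{F}_q$ for a large prime $q\geq d$. Let $C\subseteq\mathbb{F}_q^d$ consist of the evaluations, at $d$ fixed distinct points, of the polynomials of degree at most $k$. Let $\ell(c)$ be the coefficient of degree $k$ of $c\in C$. Then (\ref{dist}) holds, and the uniform measure $\nu_j$ on $\ell^{-1}(j)$ is $k$-uniform for each $j\in\mathbb{F}_q$. For $x\in X$, apply Lemma \ref{measure}(ii) with $\nu_{\phi(g^{-1}x)}$ at the vertex $g$. This defines an extension of the given action, on which the word at $1$ is a map $f_0$ into $C$ with defect zero and $\ell\circ f_0=\phi$.

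By maximality, for any $\epsilon>0$ and finite $F\subseteq H$ there is a map $f:[0,1]\times\Lambda\times Z\to C$ of defect at most $\epsilon$ such that the partition $\ell\circ f$ approximates $\phi$ within $\epsilon$ on $F$, in the sense of the definition of weak containment. Fix $s\in[0,1]$, and let $\epsilon_s$ be the defect of $f(s,\cdot,\cdot)$. For $u$ in the identity component $\Lambda^0$ and $t\in[0,1]$, let $\beta=\beta_s(u,t)$ be the measure of
\[
\{(\xi,z)\in\Lambda\times\widehat Z:f(s,\xi,\pi_0z)\neq f(s,\xi u,\pi_tz)\}.
\]
As in Claim \ref{ogp}, now using ergodicity and the choice of $T$, we get
\[
\beta\leq2\epsilon_s+4\bigl(\beta^2+\beta/81\bigr).
\]
If $\epsilon_s<1/40$, this excludes $\beta=1/8$. The function $\beta$ is continuous on the connected space $\Lambda^0\times[0,1]$ and vanishes at $(1,0)$. So $\beta<1/8$ everywhere, and the inequality gives $\beta\leq5\epsilon_s$. Thus $\beta\leq40\epsilon_s$ whatever the value of $\epsilon_s$.

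Taking $t=1$ and averaging over $u$ and $s$, we obtain
\[
\err\bigl(f\mid[0,1]\times\Lambda/\Lambda^0\bigr)\leq40\epsilon .
\]
So $\ell\circ f$ agrees with a function on $[0,1]\times\Lambda/\Lambda^0$ outside a set of measure at most $40\epsilon$. It follows that the action on $[0,1]\times\Lambda/\Lambda^0$ is action-maximal. Since $\Lambda/\Lambda^0$ is a profinite group, this action is an inverse limit of actions that factor through finite quotients of $H$. Hence $H$ has MD.

\begin{remark}
We know of no infinite group with both property (T) and MD. The corresponding question for the weaker property FD is listed as open in \cite{FW}. If there is no such group, then Theorem \ref{t3} applies to every group without property (T) that has an infinite subgroup with property (T).
\end{remark}

\end{document}
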